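\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\REG}{\mathrm{REG}}
\newcommand{\FO}{\mathrm{FO}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\arb}{\mathrm{arb}}
\newcommand{\LeafP}{\mathrm{Leaf}^{\mathrm P}}
\newcommand{\vin}{\mathrm{in}}
\newcommand{\vout}{\mathrm{out}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\bx}{\mathbf x}

\begin{document}

\title[On Straubing's Conjecture and Monoidal Quantifiers]{On Straubing's Conjecture and Second-Order Monoidal Quantifiers up to the Fourth Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Straubing conjectured that a regular language defined by a $\Sigma_k$-sentence with arbitrary numerical predicates is also defined by one with regular numerical predicates. This was known for $k=1$, and for $k=2$ if the language has a neutral letter. We prove it for $k=2,3,4$ and all regular languages, with an exponential circuit lower bound for every regular language outside the class. For languages with a neutral letter, we also determine which second-order monadic monoidal quantifiers, and which regular leaf languages, belong to these levels of the second-order hierarchy and of the relativized polynomial hierarchy.
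\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the regular languages that first-order logic can define with arbitrary built-in predicates but few quantifier alternations. A \emph{$\Sigma_k$-sentence} consists of $k$ alternating blocks of quantifiers, the first one existential, followed by a quantifier-free formula. We write $\Sigma_k[<]$, $\Sigma_k[\reg]$ and $\Sigma_k[\arb]$ for the classes of languages defined by such sentences using, respectively, the order alone, the regular numerical predicates, and arbitrary numerical predicates. The classes $\Sigma_k[\arb]$ are the levels of the depth hierarchy of non-uniform $\mathrm{AC}^0$.

Barrington, Compton, Straubing and Th\'erien \cite{BCST} proved that $\FO[\arb]\cap\REG=\FO[\reg]$. Straubing \cite{Str} conjectured that the same holds on every level:
\begin{equation}\label{conj}
\Sigma_k[\arb]\cap\REG=\Sigma_k[\reg].
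\end{equation}
The depth hierarchy theorems \cite{Sip,Has} give particular languages outside $\Sigma_k[\arb]$, whereas \eqref{conj} asks for a lower bound for \emph{every} regular language outside $\Sigma_k[\reg]$. The conjecture is known for $\Sigma_1$ and its Boolean closure \cite{Str,MPT}. Barloy, Cadilhac, Paperman and Zeume \cite{BCPZ} proved it for $k=2$ and languages with a neutral letter. To our knowledge, it has remained open for $k=2$ in general, and for each $k\ge3$ even with a neutral letter.

We prove \eqref{conj} for $k=2,3,4$, with no assumption on the language (Theorem~\ref{main}). Moreover, a regular language outside $\Sigma_k[\reg]$ needs $\Sigma_k$-circuits of size $2^{n^{\varepsilon}}$, even if bottom fan-in $n^{\varepsilon}$ is allowed. We do not settle the levels $k\ge5$.

As an application, we combine Theorem~\ref{main} with the method of Kontinen and Vollmer \cite{KV} for second-order monadic quantifiers. They read subsets of an $n$-element universe as numbers below $2^n$, which turns a second-order formula into a first-order one with built-in predicates. They remove these predicates on the first-order side and then translate back. Their aim was to collapse nested groupoidal quantifiers. The same round trip preserves quantifier blocks, so it applies to a different question: how many second-order alternations are needed to define a monoidal quantifier $Q^\star_L$? The step missing in the middle is precisely \eqref{conj}, in a version for quasi-polynomial size. Supplying it, we obtain for $k=2,3,4$ and regular $L$ with a neutral letter (Theorem~\ref{second})
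\begin{equation}\label{so}
Q^\star_L\text{ is $\Sigma^1_k$-definable}\iff L\in\Sigma_k[<].
\end{equation}
These conditions hold exactly when $\LeafP(L)\subseteq\Sigma_k^p$ relative to every oracle. That $L\in\Sigma_k[<]$ gives this inclusion is known \cite{HLSVW,BV}; for the converse on the first level see \cite{BKS,Gla}. Kontinen and Szymanik \cite{KS} used the translation to study definability of quantifiers without regard to alternation.

The proof of \eqref{conj} reduces one fixed promise problem, an unambiguous form of Sipser's function, to every regular language outside $\Sigma_k[\reg]$. The reductions are described by bracketed words, which we call templates. Their closure properties (Lemmas~\ref{ruleA} and~\ref{ruleB}) are modelled on the fixpoint rules in the separation algorithms of Place and Zeitoun \cite{PZ} for $\Sigma_2[<]$ and of Place \cite{Pla} for $\Sigma_3[<]$. Our contribution is to show that these rules produce reductions in which each output letter depends on boundedly many input bits. We also prove directly that the rules suffice, so that Theorem~\ref{main} relies only on Simon's factorization theorem and H\aa stad's switching lemma. The results are collected in Table~\ref{summary}.

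\section{Preliminaries}

\subsection{Logic and circuits}
Words are viewed as structures in the usual way \cite{Str}. A numerical predicate is \emph{regular} if a finite automaton recognizes it. The only ones we use are $x<y$, $x=y+c$, $x\equiv r\pmod q$, and the predicates fixing the distance from $x$ to an end of the word. The complements of $\Sigma_k$-languages are the $\Pi_k$-languages. A letter is \emph{neutral} for $L$ if inserting or deleting it never changes membership in $L$.

A $\Sigma_0$- or $\Pi_0$-circuit of \emph{width} $w$ is one gate computing an arbitrary Boolean function of at most $w$ input positions. A $\Sigma_{j+1}$-circuit is a disjunction of $\Pi_j$-circuits, and a $\Pi_{j+1}$-circuit is a conjunction of $\Sigma_j$-circuits. Its \emph{size} is its number of gates and its width is the largest width of a bottom gate. Expanding the quantifiers of a $\Sigma_k[\arb]$-sentence gives $\Sigma_k$-circuits of polynomial size and constant width.

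\subsection{Monoidal quantifiers and leaf languages}
As in \cite{KV}, we identify a subset of $\{0,\dots,n-1\}$ with the number below $2^n$ whose binary representation is its characteristic string. A \emph{colouring} $\chi$ assigns a letter of an alphabet $A$ to each subset, and thus spells a word $w_\chi$ of length $2^n$. For regular $L\subseteq A^*$, the \emph{monoidal quantifier} $Q^\star_L$, binding a set variable, states that $w_\chi\in L$ for the colouring given by its argument formulas.

\begin{defi}
A \emph{definition} of $Q^\star_L$ is a second-order sentence, with atoms $P_a(X)$ meaning $\chi(X)=a$, that holds iff $w_\chi\in L$, for all $n$ and $\chi$. It is a \emph{$\Sigma^1_k$-definition} if it consists of $k$ alternating blocks of second-order quantifiers, the first one existential, followed by a formula with first-order quantifiers only.
\end{defi}

A nondeterministic polynomial-time machine that prints a letter on each computation path determines a word, by reading the paths from left to right. The class $\LeafP(L)$ consists of the languages that such machines accept when acceptance means that this word lies in $L$.

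\subsection{Finite semigroups}
Simon's theorem \cite{Sim} states the following. For every morphism $\gamma$ from $B^+$ to a finite semigroup there is an $h$ such that each word has a factorization tree of height at most $h$, with letters at the leaves, in which every inner node either has two children or has children that all share one idempotent image under $\gamma$.

Suppose that finitely many symbols are given, each denoting a language over $B$. A \emph{pattern} is a sequence of letters and symbols that begins and ends with a letter and has no two adjacent symbols. It denotes the concatenation of its entries. If $k\ge2$ and the symbols denote languages in $\Pi_{k-1}[<]$, then each pattern denotes a language in $\Sigma_k[<]$: quantify the positions of its letters and relativize to the gaps.

We shall use the next lemma three times. Its argument goes back to \cite{PW,PZ}.

\begin{lem}\label{cover}
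Let $\gamma\colon B^+\to N$ be a morphism onto a finite semigroup. For each idempotent $e\in N$, let the symbol $P_e$ denote a language containing $\gamma^{-1}(e)$. Let $\nu$ map letters and symbols to a finite semigroup $Q$, and extend it multiplicatively to patterns. Let $\cG$ be a subsemigroup of $N\times Q$ such that
\begin{enumerate}
\item $(\gamma(b),\nu(b))\in\cG$ for all $b\in B$,
\item if $(e,E)\in\cG$ is idempotent, then $(e,E\,\nu(P_e)\,E)\in\cG$.
\end{enumerate}
Then there is an $\ell$ such that every $w\in B^+$ belongs to a pattern $K$ of length at most $\ell$ with $(\gamma(w),\nu(K))\in\cG$.
\end{lem}

\begin{proof}
We bound the length of $K$ by induction on the height of a factorization tree for $w$. A letter is its own pattern, and at a node with two children we concatenate. So let $w=w_1\cdots w_n$, where all $\gamma(w_i)$ equal an idempotent $e$, and let $K_i$ be the pattern for $w_i$.

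By Ramsey's theorem there is an $r$, depending only on $Q$, such that any $r$ consecutive patterns $K_i$ contain a nonempty run with idempotent image under $\nu$. Split $K_1,\dots,K_n$ into windows of $r$ patterns and a shorter remainder, and select such a run in each window. Let $E$ be the image of the run in the first window, and find the last window whose run has image $E$. If the two runs are distinct and some $K_i$ lie between them, replace these $K_i$ by one symbol $P_e$. Repeat this with the windows that follow.

There are at most $|Q|$ rounds, so at most $(2|Q|+1)r$ of the $K_i$ survive. The resulting pattern $K$ contains $w$. The pair $(e,\nu(K))$ is a product of pairs $(e,\nu(K_i))$ and of pairs $(e,E\nu(P_e)E)$ with $(e,E)\in\cG$ idempotent.
\end{proof}

\begin{lem}\label{fill}
Let $H$ be a finite semigroup with $HH=H$, and let $a_\pi,c_\pi\in H$ for $1\le\pi\le R$. There are maps $\sigma_0,\dots,\sigma_R,\tau_1,\dots,\tau_R\colon\{1,\dots,R\}\to H$ such that, for all $\pi$ and all $n_1,\dots,n_R\ge0$,
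\[
\sigma_0(\pi)\prod_{i=1}^{\pi-1}\bigl(\tau_i(\pi)^{n_i}\sigma_i(\pi)\bigr)=a_\pi,
\qquad
\sigma_\pi(\pi)\prod_{i=\pi+1}^{R}\bigl(\tau_i(\pi)^{n_i}\sigma_i(\pi)\bigr)=c_\pi .
\]
\end{lem}

\begin{proof}
Write $a_\pi$ as a product of $|H|+2$ elements. Two nonempty proper prefixes have the same product, and hence $a_\pi=a'ga''$ with $a',g,a''\in H$ and $g$ idempotent. If $\pi=1$, put $\sigma_0(\pi)=a_\pi$. Otherwise put $\sigma_0(\pi)=a'g$ and $\sigma_{\pi-1}(\pi)=ga''$, and give the value $g$ to the other terms of the first equation. The second equation involves different terms and is solved in the same way.
\end{proof}

\section{Unambiguous trees}

This section introduces the promise problem from which we reduce.

\begin{defi}
Let $R\ge2$. A \emph{tree of height $k$} is a complete $R$-ary tree of that height. Given truth values at the leaves, an inner node is \emph{true} iff all its children are false. An assignment to the leaves is a \emph{state} if no node has two true children. In a state, an inner node has \emph{status} $0$ if it is true, and status $i\in\{1,\dots,R\}$ if its $i$th child is true. A node of height $1$ is called a \emph{row}, and a true row is called \emph{blank}.
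\end{defi}

Lower bounds for such variants of Sipser's function are familiar from oracle constructions \cite{SL,ST}. We give a short proof of the one we need. The \emph{sensitivity} of a Boolean function at an input is the number of single bit flips that change its value.

\begin{lem}\label{sens}
There is a constant $c$ with the following property. If $f$ has an AND/OR circuit of depth $d$ with $S$ gates, and $\mu\ge1$ is an integer, then $f$ has sensitivity at least $(\mu+1)(c\mu)^d$ on at most a fraction $2S2^{-\mu}$ of its inputs.
\end{lem}

\begin{proof}
Choose a uniform input, free each variable independently with probability $q=(c\mu)^{-d}$, and fix the others according to the input. By $d$ applications of the switching lemma (\cite{Has}; see \cite[Chapter~4]{OD}), the restricted function has a decision tree of depth at most $\mu$, except with probability $S2^{-\mu}$. If the sensitivity at the input is at least $(\mu+1)/q$, then with probability at least $1/2$ more than $\mu$ sensitive variables are free. In that case no such decision tree exists.
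\end{proof}

\begin{thm}\label{lower}
Let $k\ge1$, let $R$ be sufficiently large, and put $\lambda=\lceil R^{1/(k+3)}\rceil$. No $\Sigma_k$-circuit of size at most $2^\lambda$ and width at most $\lambda$ accepts all states of a tree of height $k$ with true root and rejects all states with false root.
\end{thm}

\begin{proof}
Call a circuit within these bounds \emph{small}. For each inner node $v$ choose $c(v)\in\{1,\dots,R\}$ uniformly and independently. We define states $x_v^1$ and $x_v^0$ of the subtree at $v$ that make $v$ true and false, respectively. For a leaf they are the two truth values. For an inner node, $x^1_v$ uses $x^0_u$ at every child $u$. Let $x_v^{[i]}$ be the same except that it uses $x^1_u$ at the $i$th child $u$, and put $x^0_v=x_v^{[c(v)]}$.

For $v$ of height $j\le k$, let $p_j$ be the maximum, over all small $\Sigma_j$-circuits $C$, of the probability that $C$ accepts $x_v^1$ but rejects $x_v^{[i]}$ for at least $R/2$ values of $i$. It suffices to show that $p_k<1$. We have $p_1=0$, since an accepting bottom gate reads at most $\lambda<R/2$ leaves.

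Let $j\ge2$, let $u_1,\dots,u_R$ be the children of $v$, and let $C$ be a disjunction of $\Pi_{j-1}$-circuits $H$. Call $i$ \emph{unstable} for $H$ if at least $R/2$ of the possible replacements of $c(u_i)$ change the value of $H$ on $x^1_v$. Consider two events.
\begin{enumerate}
\item[(a)] Some $H$ has at least $R/2$ unstable indices.
\item[(b)] Some $H$ rejects some $x_v^{[i]}$, but accepts it for at least $R/2$ values of $b$ once its part $x^1_{u_i}$ is replaced by $x^{[b]}_{u_i}$.
\end{enumerate}
Suppose that neither occurs and that $H$ accepts $x^1_v$. By the failure of (b), $H$ accepts $x_v^{[i]}$ for every $i$ that is not unstable. By the failure of (a), $C$ then rejects fewer than $R/2$ of the $x_v^{[i]}$. Thus $p_j$ is bounded by the probability of (a) or (b).

Fixing the leaves outside the subtree at $u_i$ turns $\neg H$ into a small $\Sigma_{j-1}$-circuit. So (b) has probability at most $2^\lambda Rp_{j-1}\le2^{2\lambda}p_{j-1}$.

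For (a), fix $H$ and all choices strictly below the $u_i$. Draw two independent candidates for each $c(u_i)$, and let a uniform bit $\xi_i$ select one of them. Given the candidates, the value of $H$ on $x^1_v$ is a function $f(\xi)$. It has a circuit of depth at most $k+1$ with at most $2^{2\lambda+1}$ gates. Given the selected candidates, each unstable $i$ is sensitive for $f$ at $\xi$ with probability at least $1/2$, independently. Hence $R/2$ unstable indices give sensitivity at least $\lfloor R/4\rfloor$ with probability at least $1/2$. Apply Lemma~\ref{sens} with $\mu=2k\lambda$; its threshold is $O(\lambda^{k+2})$, which is below $\lfloor R/4\rfloor$. Summing over $H$, we bound the probability of (a) by $2^{3\lambda+3-\mu}$.

Altogether $p_j\le2^{3\lambda+3-\mu}+2^{2\lambda}p_{j-1}$, and so $p_k\le k2^{3-\lambda}<1$.
\end{proof}

\section{Templates}

In this section we construct reductions from trees to a regular language. Fix a regular $L\subseteq A^*$ with syntactic morphism $\alpha$.

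\subsection{Paths}
We first replace $L$ by a language of paths, in the manner of \cite{PZsucc}. Choose $d\ge1$ with $\alpha(A^d)=\alpha(A^{2d})$, and let $V$ be the set of idempotents of the semigroup $\alpha(A^d)$. Form a graph with vertex set $V\cup\{\vin,\vout\}$. Its edges are the triples $(u,m,v)$ with $u\ne\vout$ and $v\ne\vin$, where $m\in\alpha(A^d)$ if $v\in V$, and $m\in\alpha(A^*)$ if $v=\vout$. Let $B$ be the set of edges.

The \emph{label} of the edge $(u,m,v)$ is $mv$, or $m$ if $v=\vout$. The label of a path is the product of the labels of its edges. Paths are nonempty, and a path from $\vin$ to $\vout$ is \emph{complete}. Let $L'\subseteq B^*$ consist of all words except the complete paths whose label is outside $\alpha(L)$.

Let $\beta$ map the empty word to $1$, each path to the tuple of its endpoints, its label and its set of edges, and every other word to $0$. This is a morphism from $B^*$ onto a finite monoid $M$, and it recognizes $L'$. An idempotent $e\notin\{0,1\}$ is the image of a closed path. We write $C_e$ for its set of edges, and put $C_0=B$.

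\begin{lem}\label{transfer}
Let $k\ge2$ and $L'\in\Sigma_k[<]$. Then $L\in\Sigma_k[\reg]$. If $L$ has a neutral letter, then $L\in\Sigma_k[<]$.
\end{lem}

\begin{proof}
Put $g=d(|\alpha(A^d)|+1)$. In a word of length $g$, two of the prefixes of lengths $d,2d,\dots,g$ have the same image. So we can fix for each such word a factorization $uv$ and an $e\in V$ such that $|u|$ is a positive multiple of $d$ and $\alpha(u)e=\alpha(u)$. Cut a nonempty word $w$ into segments of length $g$ and a last segment $z$ with $1\le|z|\le g$. This gives $w=u_1v_1\cdots u_nv_nz$ and a complete path
\[
(\vin,\alpha(u_1),e_1)\,(e_1,\alpha(v_1u_2),e_2)\cdots(e_n,\alpha(v_nz),\vout)
\]
with label $\alpha(w)$; for $n=0$ take $(\vin,\alpha(z),\vout)$.

Represent its edges by the positions $0,g,\dots,ng$ of $w$. The edge at a position is determined by a neighbourhood of bounded radius, so it has both a $\Sigma_1[\reg]$- and a $\Pi_1[\reg]$-definition. Substitute these in a sentence for $L'$, absorb their quantifiers in the innermost block, and restrict the original quantifiers to multiples of $g$. This defines $L$ on nonempty words, and the empty word can be added or removed since $k\ge2$.

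If $L$ has a neutral letter, then $1\in V$ and $\alpha(A)\subseteq\alpha(A^d)$. For $w=a_1\cdots a_n$ use the path
$(\vin,1,1)(1,\alpha(a_1),1)\cdots(1,\alpha(a_n),1)(1,1,\vout)$.
Its two extra positions are eliminated by a case distinction in each quantifier block.
\end{proof}

\subsection{Brackets}
A template is a path in which the rows of a tree can switch closed subpaths off.

\begin{defi}
A \emph{template} over one or more disjoint trees is a path, or the empty word, with well-nested brackets. Each bracket $[\,\cdot\,]_\rho$ encloses a closed path and is marked with a row $\rho$. The \emph{size} $|T|$ of a template $T$ is the length of its underlying word, and its \emph{depth} is the nesting depth of its brackets.

Given a state $\bx$ of the trees, the word $T(\bx)$ results from deleting the contents of all brackets whose row is blank. The \emph{value} of $T$ in $\bx$ is $\beta(T(\bx))$. The template is \emph{exposed} if each edge occurring in it also occurs outside all brackets. A family of templates, for varying $R$, is \emph{bounded} if its members have depth $O(1)$ and size $R^{O(1)}$.
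\end{defi}

Every value of an exposed template records the endpoints and the edge set of its underlying word. In particular, an exposed template that takes the value $1$ is empty.

\begin{lem}\label{encode}
Let $T$ be a template of depth at most $D$ whose underlying word is a complete path. There is a map from leaf assignments to words over $A$ of a fixed length $O(|T|R^D)$ such that each letter depends on at most $D$ leaves, and each state $\bx$ is mapped to a word whose image under $\alpha$ is the label of $T(\bx)$.
\end{lem}

\begin{proof}
For $m\in\alpha(A^d)$ fix $w_m\in A^d$ with $\alpha(w_m)=m$. Encode an edge $(u,m,v)$ by $w_mw_v$ if $v\in V$, and by some fixed word with image $m$ if $v=\vout$. Encode a concatenation by concatenating. If $T'$ is closed at $v$, then $v\in V$, and we encode $[T']_\rho$ by $R$ slots of equal length. Slot $j$ holds the encoding of $T'$ if the $j$th leaf of $\rho$ is true, and a power of $w_v$ otherwise.

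A letter depends on one leaf for each enclosing bracket, and the length bound is clear. Let $\bx$ be a state. For a subtemplate $T'$ starting at $v\in V$, with encoding $y$, induction gives
\[
v\cdot\alpha(y)=v\cdot\mathrm{label}(T'(\bx)).
\]
Indeed, the right-hand side is unchanged when multiplied on the right by the last vertex of $T'$, if that vertex lies in $V$. This handles concatenation and absorbs the powers of $w_v$ in a bracket, of whose slots exactly one holds $T'$ unless the row is blank. Finally, the first edge of $T$ lies in no bracket, and its label absorbs its last vertex in the same way.
\end{proof}

The next construction hides one template inside a power of another.

\begin{lem}\label{insert}
Let $Y$ be an exposed template that is closed at $v$. Let $W$ be a template that is empty or closed at $v$ and uses only edges of $Y$. For each row $\rho$ there is a template $W\ltimes_\rho Y$, of size at most $3|W||Y|$ and of depth at most one more than the sum of the two depths, such that
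\[
(W\ltimes_\rho Y)(\bx)=
\begin{cases}
W(\bx)&\text{if $\rho$ is blank in $\bx$,}\\
Y(\bx)^{2|W(\bx)|}&\text{otherwise.}
\end{cases}
\]
\end{lem}

\begin{proof}
For each vertex $u$ visited by $Y$, choose a factorization $Y=Y'_uY''_u$ at a visit to $u$ outside all brackets, with $Y'_v$ empty. For each edge $b$ of $Y$, choose a factorization $Y=Y_b^-\,b\,Y_b^+$ at an occurrence outside all brackets. Both are possible because $Y$ is exposed. In $W$, replace each edge $b$, leading from $u$ to $u'$, by
\[
[\,Y''_uY_b^-\,]_\rho\;b\;[\,Y_b^+Y'_{u'}\,]_\rho ,
\]
omitting empty brackets. The new brackets enclose closed paths at $u$ and at $u'$, and the brackets of $W$ still enclose closed paths.

If $\rho$ is blank, we obtain $W(\bx)$. Otherwise each edge of $W(\bx)$ contributes $(Y''_uYY'_{u'})(\bx)$. Since $Y'_uY''_u=Y$ and $Y''_v=Y$, the result is the stated power.
\end{proof}

\subsection{Realizable types}
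We now describe what bounded families can compute over trees of heights $2$ and $3$.

\begin{defi}
A \emph{type} is an element of the monoid $M\times2^M$. A \emph{profile} is a tuple $\theta=(\theta_0,\dots,\theta_R)$ of nonzero elements of $M$. It \emph{has type} $(t,S)$ if $\theta_0=t$ and $\theta_1,\dots,\theta_R\in S$. An exposed template over a tree of height $3$ \emph{realizes} $\theta$ if its value is $\theta_j$ whenever the root has status $j$.

A \emph{mixed type} is a pair $(r,\cE)$ with $r\in M$ and $\cE$ a set of types; these are multiplied componentwise. Its \emph{instances} are the tuples $(r;\theta^1,\dots,\theta^R)$ in which $r\ne0$ and each $\theta^i$ is a profile having a type in $\cE$. An exposed template over two disjoint trees, of heights $2$ and $3$, \emph{realizes} this instance if its value is $r$ whenever the first root has status $0$, and $\theta^i_j$ whenever the roots have statuses $i\ge1$ and $j$.

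A type is \emph{realizable} if a bounded family realizes all its profiles, for all $R\ge2$. The same term is used for a mixed type and its instances. We write $\cS$ for the set of realizable types, and $\cS_C$ for the set of $(t,S)\in\cS$ with $t\in\beta(C^*)$.
\end{defi}

Types and mixed types with first component $0$ are vacuously realizable. Realizability is preserved when the second component shrinks. A word $w$ without brackets shows that $(\beta(w),\{\beta(w)\})\in\cS$, and that $(\beta(w),\{(\beta(w),\{\beta(w)\})\})$ is realizable. A profile of a product of two types is a coordinatewise product of profiles of the factors. Concatenating templates therefore shows that realizable types, and realizable mixed types, are closed under products. Two further closure properties are needed.

\begin{lem}\label{ruleA}
If $(e,\cE)$ is an idempotent realizable mixed type and $e\notin\{0,1\}$, then $(e,\cE\,\cS_{C_e}\,\cE)$ is realizable.
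\end{lem}

\begin{proof}
Let $e$ be closed at $v$, and let $H$ be the set of profiles having a type in $\cE$. For each map $\sigma\colon\{1,\dots,R\}\to H$ take a template $Y_\sigma$ realizing $(e;\sigma(1),\dots,\sigma(R))$. It is closed at $v$ and has edge set $C_e$. Hence all entries of profiles in $H$ are images of closed paths at $v$. Their products are nonzero, so $H$ is a semigroup, and $HH=H$.

Consider an instance $(e;\theta^1,\dots,\theta^R)$ of the new mixed type. Write $\theta^\pi=a_\pi z_\pi c_\pi$, where $a_\pi,c_\pi\in H$ and $z_\pi$ has a type in $\cS_{C_e}$. Let $W_\pi$ realize $z_\pi$ over the tree of height $3$. Its edges lie in $C_e$, and it is empty or closed at $v$ because $\theta^\pi$ has nonzero entries. Let $\rho_1,\dots,\rho_R$ be the rows of the tree of height $2$. With the maps of Lemma~\ref{fill}, put
\[
T=Y_{\sigma_0}\prod_{i=1}^R\bigl((W_i\ltimes_{\rho_i}Y_{\tau_i})\,Y_{\sigma_i}\bigr).
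\]
This template is exposed, because $Y_{\sigma_0}$ is. If the first root has status $0$, then no $\rho_i$ is blank, and $T$ has value $e$. If the statuses are $\pi\ge1$ and $j$, then $\rho_\pi$ is the only blank row among the $\rho_i$. By Lemmas~\ref{insert} and~\ref{fill}, the value of $T$ is then the $j$th entry of $a_\pi z_\pi c_\pi$. As there are only finitely many types, the templates $W_\pi$ can be taken from one bounded family. So the templates $T$ form a bounded family.
\end{proof}

\begin{lem}\label{ruleB}
Let $(e,F)\in\cS$ be idempotent, with $e\notin\{0,1\}$. Let $X\subseteq M$ be such that $(r,\{(e,F)\})$ is realizable for every $r\in X\setminus\{1\}$. Then $(e,FXF)\in\cS$.
\end{lem}

\begin{proof}
As before, $H=F\setminus\{0\}$ consists of images of closed paths at one vertex, and $HH=H$. For $\sigma\colon\{1,\dots,R\}\to H$ let $Y_\sigma$ realize the profile $(e,\sigma(1),\dots,\sigma(R))$. Consider a profile of the new type, with entries $e$ and $a_\pi r_\pi c_\pi$, where $a_\pi,c_\pi\in H$ and $r_\pi\in X$. Take the maps of Lemma~\ref{fill}.

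If $r_i=1$, let $Z_i$ be empty. Otherwise put $\theta=(e,\tau_i(1),\dots,\tau_i(R))$ and take a template realizing $(r_i;\theta,\dots,\theta)$. Identify its tree of height $2$ with the subtree at the $i$th child of the root of its tree of height $3$, and call the result $Z_i$. That child has status $0$ exactly when the root has status $i$. Thus $Z_i$ has value $r_i$ in status $i$, and value $\theta_j$ in each status $j\ne i$. By Lemma~\ref{fill}, the exposed template
\[
Y_{\sigma_0}Z_1Y_{\sigma_1}\cdots Z_RY_{\sigma_R}
\]
realizes the given profile. These templates form a bounded family.
\end{proof}

\section{Regular languages}

We keep the notation of the previous section and show that the templates built there cover every obstruction to definability. Call $(t,s)\in M^2$ a \emph{$\Sigma_j$-pair} if every language in $\Sigma_j[<]$ that contains $\beta^{-1}(t)$ meets $\beta^{-1}(s)$. The first lemma is one half of a characterization due to Place and Zeitoun \cite{PZ}.

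\begin{lem}\label{obstruction}
Let $k\ge2$ and $L'\notin\Sigma_k[<]$. Then there are $p,q\in M$ and a $\Sigma_{k-1}$-pair $(t,e)$, with $e\ne1$ idempotent, such that $peq\in\beta(L')$ and $peteq\notin\beta(L')$.
\end{lem}

\begin{proof}
Write $s\preceq s'$ if $psq\in\beta(L')$ implies $ps'q\in\beta(L')$ for all $p,q\in M$. This preorder is compatible with multiplication. Suppose that the conclusion fails, so that $e\preceq ete$ for all pairs as in the statement.

Let $e\ne1$ be idempotent. For each $t$ such that $(t,e)$ is not a $\Sigma_{k-1}$-pair, choose a $\Sigma_{k-1}[<]$-language witnessing this. Let $P_e$ be the complement of their union. Then $P_e\in\Pi_{k-1}[<]$, it contains $\beta^{-1}(e)$, and $(t,e)$ is a $\Sigma_{k-1}$-pair for each $t\in\beta(P_e)$.

Apply Lemma~\ref{cover} to $\beta$ on $B^+$, with $Q=2^M$ and $\nu$ the image under $\beta$. Let $\cG$ consist of the pairs $(s,S)$ such that $s\preceq s'$ for all $s'\in S$. Condition~(2) holds since $e\preceq ete\preceq s'ts''$ for $s',s''\in E$ and $t\in\beta(P_e)$. Hence each nonempty word of $L'$ lies in a pattern of bounded length contained in $L'$. There are finitely many such patterns, so $L'\in\Sigma_k[<]$, a contradiction.
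\end{proof}

For the next two lemmas, let $P_e$ denote $C_e^*$ for each idempotent $e\ne1$. We call patterns over these symbols \emph{simple}. They denote languages in $\Sigma_2[<]$. Assign sets of types to them by
\[
\nu(b)=\{(\beta(b),\{\beta(b)\})\},\qquad\nu(P_e)=\cS_{C_e}.
\]

\begin{lem}\label{two}
There is an $\ell$ such that every $y\in B^+$ lies in a simple pattern $K$ of length at most $\ell$ for which $(\beta(y),\nu(K))$ is realizable.
\end{lem}

\begin{proof}
Apply Lemma~\ref{cover} to $\beta$ on $B^+$, with $\cG$ the set of realizable mixed types whose first component is not $1$. Condition~(2) is Lemma~\ref{ruleA}, and is vacuous for $e=0$.
\end{proof}

\begin{lem}\label{three}
If $(t,s)$ is a $\Sigma_3$-pair and $t\notin\{0,1\}$, then $(t,\{s\})\in\cS$.
\end{lem}

\begin{proof}
The idea is to attach types to words in a way that survives cutting the word along a simple pattern. Fix $\ell$ from Lemma~\ref{two}. Call a path $x$ \emph{good} for $F\subseteq M$ if for every factorization $x=x_0b_1x_1\cdots b_nx_n$, with $0\le n\le\ell$ marked letters $b_i$, there are sets $S_i$ such that
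\begin{equation}\label{good}
(\beta(x_i),S_i)\in\cS\ \text{ for all $i$},\qquad F\subseteq S_0\,\beta(b_1)\,S_1\cdots\beta(b_n)\,S_n .
\end{equation}
Taking $n=0$ shows that then $(\beta(x),F)\in\cS$. A letter $b$ is good for $\{\beta(b)\}$. If $x$ and $x'$ are good for $F$ and $F'$, and $xx'$ is a path, then $xx'$ is good for $FF'$, since $\cS$ is closed under products.

Let $\gamma\colon B^+\to N$ be a morphism onto a finite semigroup such that $\gamma(x)$ determines $\beta(x)$ and the set of simple patterns of length at most $\ell$ containing $x$. For an idempotent $f\in N$, let $P'_f$ be the set of words that lie in no simple pattern of length at most $\ell$ disjoint from $\gamma^{-1}(f)$. Then $P'_f\in\Pi_2[<]$ and $\gamma^{-1}(f)\subseteq P'_f$.

We apply Lemma~\ref{cover} to $\gamma$ and the symbols $P'_f$, with $Q=2^M$ and the image under $\beta$ as the valuation. Let $\cG$ consist of the pairs $(\gamma(x),F)$ such that $\beta(x)=0$ or $x$ is good for $F$. By the remarks above, only condition~(2) needs checking.

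Let $(f,F)\in\cG$ be idempotent, with witness $x$. Then $e=\beta(x)$ is idempotent, and we may assume that $e\ne0$. Put $X=\beta(P'_f)$. We claim that $(r,\{(e,F)\})$ is realizable for each $r\in X\setminus\{1\}$.

Choose $y\in P'_f$ with $\beta(y)=r$, and let $K$ be its pattern from Lemma~\ref{two}. By the definitions of $P'_f$ and $\gamma$, we have $x\in K$. Mark the letters of $K$ in $x$, and take sets $S_i$ as in \eqref{good}. If $x_i$ corresponds to a symbol denoting $C^*$, then $(\beta(x_i),S_i)\in\cS_C$. Every other $x_i$ is empty, and then $S_i\subseteq\{0,1\}$. Therefore $\nu(K)$ contains a type $(e,S')$ with $F\setminus\{0\}\subseteq S'$. Since $(r,\nu(K))$ is realizable, the claim follows.

Lemma~\ref{ruleB} now gives $(e,F')\in\cS$ for $F'=FXF$. We show that $x^{\ell+1}$ is good for $F'$. If at most $\ell$ of its letters are marked, then some copy of $x$ has no mark. Use the type $(e,F')$ for that copy, and the goodness of $x$ for $F$ in the other copies. Multiplying the types inside each gap gives \eqref{good}, because $FF'=F'F=F'$. As $\gamma(x^{\ell+1})=f$, condition~(2) holds.

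By Lemma~\ref{cover}, each word in $\beta^{-1}(t)$ lies in a pattern $K'$ of bounded length over the symbols $P'_f$ such that $(t,\beta(K'))\in\cS$. The union of these finitely many patterns is in $\Sigma_3[<]$, so it meets $\beta^{-1}(s)$. Thus $s\in\beta(K')$ for one of them.
\end{proof}

\begin{prop}\label{reduction}
Let $k\in\{2,3,4\}$ and $L'\notin\Sigma_k[<]$. There is a constant $D$ such that for every $R\ge2$ there are an $n$ with $R\le n\le R^D$ and a map from the leaf assignments of a tree of height $k$ to $A^n$ with the following properties. Each letter depends on at most $D$ leaves, and a state is mapped into $L$ iff its root is true.
\end{prop}

\begin{proof}
Take $p,q,t,e$ from Lemma~\ref{obstruction}. Then $peteq$ is the image of a complete path with label outside $\alpha(L)$. Consequently $t,e\notin\{0,1\}$, both are closed at the same vertex, and $peq$ is the image of a complete path with label in $\alpha(L)$. For $m\in M$ fix a word $y_m\in\beta^{-1}(m)$.

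We first find a bounded family of templates $Z$, over trees of height $k-1$, that have value $t$ if the root is true and value $e$ if it is false.

For $k=2$, all edges of $y_t$ lie in $C_e$, since the occurrence of an edge is a $\Sigma_1[<]$-property. Take $Z=y_t\ltimes_\rho y_e$, where $\rho$ is the only row.

For $k=3$, the patterns that Lemma~\ref{two} gives for the words in $\beta^{-1}(t)$ have a union in $\Sigma_2[<]$. So one of them, say $K$, contains a word $x$ with $\beta(x)=e$. Giving each gap $z$ of $x$ the type $(\beta(z),\{\beta(z)\})$ shows that $(e,\{e\})\in\nu(K)$. Take a template realizing $(t;\theta,\dots,\theta)$ with $\theta=(e,\dots,e)$. Fix any state of its tree of height $3$, and resolve the brackets belonging to that tree accordingly. The result is $Z$.

For $k=4$, Lemma~\ref{three} gives a template realizing the profile $(t,e,\dots,e)$.

Now let $Z_i$ be a copy of $Z$ over the subtree at the $i$th child of the root of a tree of height $k$. The template
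\[
y_p\,y_e\,Z_1\,y_e\,Z_2\cdots Z_R\,y_e\,y_q
\]
has value $peq$ if the root is true. If the root is false, exactly one child is true, and the value is $peteq$. Apply Lemma~\ref{encode}. The template contains a bracket, so the encoding has length at least $R$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Let $k\in\{2,3,4\}$. For a regular language $L$ the following are equivalent.
\begin{enumerate}
\item $L\in\Sigma_k[\reg]$.
\item $L\in\Sigma_k[\arb]$.
\item For every $\varepsilon>0$ and all sufficiently large $n$, the words of $L$ of length $n$ are recognized by a $\Sigma_k$-circuit of size at most $2^{n^\varepsilon}$ and width at most $n^\varepsilon$.
\end{enumerate}
If $L$ has a neutral letter, they are also equivalent to $L\in\Sigma_k[<]$.
\end{thm}

\begin{proof}
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are immediate. Assume (3). By Lemma~\ref{transfer} it suffices to show that $L'\in\Sigma_k[<]$. If not, take $D$ from Proposition~\ref{reduction} and put $\varepsilon=1/(2D(k+3))$. Composing the circuit for $L$ with the reduction keeps its size and multiplies its width by at most $D$. For large $R$ this contradicts Theorem~\ref{lower}.
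\end{proof}

Taking complements gives the same theorem for $\Pi_2$, $\Pi_3$ and $\Pi_4$.

\section{Complexity results}

This section carries Theorem~\ref{main} to second-order logic by the translation of \cite{KV}. We first record a consequence for decidability.

\begin{cor}\label{decide}
For $k\in\{2,3,4\}$ it is decidable whether a given regular language belongs to $\Sigma_k[\arb]$.
\end{cor}

\begin{proof}
By Lemma~\ref{transfer} and the proof of Theorem~\ref{main}, we have $L\in\Sigma_k[\arb]$ iff $L'\in\Sigma_k[<]$. An automaton for $L'$ can be computed from one for $L$. Membership of a regular language in $\Sigma_k[<]$ is decidable for $k=2$ \cite{PW}, $k=3$ \cite{PZ} and $k=4$ \cite{Pla}.
\end{proof}

The next theorem shows that neither higher arity nor built-in relations can save an alternation in the definition of a monoidal quantifier on these levels.

\begin{thm}\label{second}
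Let $k\in\{2,3,4\}$, and let $L$ be a regular language with a neutral letter. The following are equivalent.
\begin{enumerate}
\item $L\in\Sigma_k[<]$.
\item $Q^\star_L$ has a $\Sigma^1_k$-definition with monadic variables and no built-in relation other than $<$.
\item $Q^\star_L$ has a $\Sigma^1_k$-definition with variables of any arity and arbitrary built-in relations.
\item $\LeafP(L)\subseteq\Sigma^p_k$ relative to every oracle.
\end{enumerate}
\end{thm}

\begin{proof}
For (1)$\Rightarrow$(2), replace each variable $x$ in a sentence for $L$ by a set variable $X$, and $P_a(x)$ by $P_a(X)$. Replace $x=y$ and $x<y$ by the first-order formulas that compare two sets as binary numbers. The quantifier blocks are preserved, and the new sentence holds for $\chi$ iff the old one holds in $w_\chi$. The implication (2)$\Rightarrow$(3) is trivial.

For (3)$\Rightarrow$(1) we translate in the other direction. Fix $n$, and read each set as a position in a word of length $N=2^n$. A block of second-order quantifiers becomes a layer of gates of fan-in $2^{n^{O(1)}}$. Once all second-order variables are fixed, the remaining formula depends only on the colours of the boundedly many sets named by set variables. So $L$ has $\Sigma_k$-circuits of size $2^{(\log N)^{O(1)}}$ and constant width for lengths $N=2^n$. Padding with the neutral letter extends this to all lengths, and Theorem~\ref{main} gives (1).

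For (1)$\Rightarrow$(4), let the variables of a sentence for $L$ range over computation paths, as in \cite{BV}. Being a path, the order of two paths, and the letter printed on a path are all computable in polynomial time with the oracle.

Finally, suppose that (1) fails. We refute (4) by the diagonalization of \cite{FSS}. Let an oracle encode, for each $n$, a colouring $\chi_n$ of the subsets of $\{0,\dots,n-1\}$. The language $\{1^n\mid w_{\chi_n}\in L\}$ lies in $\LeafP(L)$ relative to that oracle.

Consider a relativized $\Sigma^p_k$-predicate on input $1^n$, with everything in the oracle except $\chi_n$ fixed. Its matrix is a decision tree of depth $n^{O(1)}$ in the letters of $w_{\chi_n}$. Write this tree in disjunctive or conjunctive form, so that it merges with the last quantifier. This gives a $\Sigma_k$-circuit of size $2^{n^{O(1)}}$ and width $n^{O(1)}$. By Theorem~\ref{main} and padding, for infinitely many $n$ it errs on some colouring. We can therefore defeat the predicates one at a time. At each stage we choose such an $n$ beyond the part of the oracle fixed so far, and then fix $\chi_n$ and all strings that the predicate can query on $1^n$.
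\end{proof}

Table~\ref{summary} lists what is now known about the regular languages on each level.

\begin{table}[ht]
\caption{Regular languages definable with arbitrary numerical predicates}\label{summary}
\centering
\begin{tabular}{|c|c|c|}
\hline
Logic & With a neutral letter & In general\\
\hline\hline
$\Sigma_1[\arb]$ & $\Sigma_1[<]$ \cite{Str} & $\Sigma_1[\reg]$ \cite{Str}\\
$\Sigma_2[\arb]$ & $\Sigma_2[<]$ \cite{BCPZ} & $\Sigma_2[\reg]$, Thm \ref{main}\\
$\Sigma_3[\arb]$ & $\Sigma_3[<]$, Thm \ref{main} & $\Sigma_3[\reg]$, Thm \ref{main}\\
$\Sigma_4[\arb]$ & $\Sigma_4[<]$, Thm \ref{main} & $\Sigma_4[\reg]$, Thm \ref{main}\\
$\Sigma_k[\arb]$, $k\ge5$ & open & open\\
$\FO[\arb]$ & $\FO[<]$ \cite{BCST} & $\FO[\reg]$ \cite{BCST}\\
\hline
\end{tabular}
\end{table}

\section{Conclusion}

Two questions remain. The first is whether \eqref{conj} holds for $k\ge5$. Theorem~\ref{lower} and Lemmas~\ref{transfer}, \ref{encode} and~\ref{obstruction} are valid on all these levels. Hence \eqref{conj} and \eqref{so} would follow for level $k$ if the $\Sigma_{k-1}$-pairs of Lemma~\ref{obstruction} always had bounded families of templates over trees of height $k-1$. We have proved this only for $k-1\le3$.

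The second question is whether Straubing's conjecture holds for the Boolean closures of $\Sigma_2$, $\Sigma_3$ and $\Sigma_4$. An approach along the present lines would need templates for arbitrarily long alternating chains in place of pairs.

\begin{thebibliography}{99}

\bibitem{BCPZ} C.~Barloy, M.~Cadilhac, C.~Paperman, and T.~Zeume. The regular languages of first-order logic with one alternation. In \emph{Proc. LICS}, 2022.

\bibitem{BCST} D.~A.~M. Barrington, K.~Compton, H.~Straubing, and D.~Th\'erien. Regular languages in $\mathrm{NC}^1$. \emph{J. Comput. Syst. Sci.} 44, 1992.

\bibitem{BKS} B.~Borchert, D.~Kuske, and F.~Stephan. On existentially first-order definable languages and their relation to NP. \emph{RAIRO Theor. Inform. Appl.} 33, 1999.

\bibitem{BV} H.-J. Burtschick and H.~Vollmer. Lindstr\"om quantifiers and leaf language definability. \emph{Int. J. Found. Comput. Sci.} 9, 1998.

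\bibitem{FSS} M.~Furst, J.~B. Saxe, and M.~Sipser. Parity, circuits, and the polynomial-time hierarchy. \emph{Math. Systems Theory} 17, 1984.

\bibitem{Gla} C.~Gla\ss er. Languages polylog-time reducible to dot-depth 1/2. \emph{J. Comput. Syst. Sci.} 73, 2007.

\bibitem{Has} J.~H\aa stad. Almost optimal lower bounds for small depth circuits. In \emph{Proc. STOC}, 1986.

\bibitem{HLSVW} U.~Hertrampf, C.~Lautemann, T.~Schwentick, H.~Vollmer, and K.~W. Wagner. On the power of polynomial time bit-reductions. In \emph{Proc. Structure in Complexity Theory}, 1993.

\bibitem{KS} J.~Kontinen and J.~Szymanik. A characterization of definability of second-order generalized quantifiers with applications to non-definability. \emph{J. Comput. Syst. Sci.} 80, 2014.

\bibitem{KV} J.~Kontinen and H.~Vollmer. On second-order monadic monoidal and groupoidal quantifiers. \emph{Log. Methods Comput. Sci.} 6(3:25), 2010.

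\bibitem{MPT} A.~Maciel, P.~P\'eladeau, and D.~Th\'erien. Programs over semigroups of dot-depth one. \emph{Theoret. Comput. Sci.} 245, 2000.

\bibitem{OD} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{PW} J.-\'E. Pin and P.~Weil. Polynomial closure and unambiguous product. \emph{Theory Comput. Syst.} 30, 1997.

\bibitem{Pla} T.~Place. Separating regular languages with two quantifier alternations. \emph{Log. Methods Comput. Sci.} 14(4), 2018.

\bibitem{PZ} T.~Place and M.~Zeitoun. Going higher in first-order quantifier alternation hierarchies on words. \emph{J. ACM} 66, 2019.

\bibitem{PZsucc} T.~Place and M.~Zeitoun. Adding successor: a transfer theorem for separation and covering. \emph{ACM Trans. Comput. Log.} 21, 2020.

\bibitem{SL} M.-J. Sheu and T.~J. Long. UP and the low and high hierarchies: a relativized separation. \emph{Math. Systems Theory} 29, 1996.

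\bibitem{Sim} I.~Simon. Factorization forests of finite height. \emph{Theoret. Comput. Sci.} 72, 1990.

\bibitem{Sip} M.~Sipser. Borel sets and circuit complexity. In \emph{Proc. STOC}, 1983.

\bibitem{ST} H.~Spakowski and R.~Tripathi. On the power of unambiguity in alternating machines. \emph{Theory Comput. Syst.} 41, 2007.

\bibitem{Str} H.~Straubing. \emph{Finite Automata, Formal Logic, and Circuit Complexity}. Birkh\"auser, 1994.

\end{thebibliography}

\end{document}
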